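\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{qu}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\title[Taut and stably taut contact structures]{Taut contact structures need not be tight, but stably taut ones are}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We settle the conjecture of Eliashberg and Thurston that taut contact structures are tight. The conjecture is false, since every contact structure on a closed $3$-manifold with infinite fundamental group is taut. It becomes true once tautness is required to survive $C^\infty$-small perturbations of the transverse flow.
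\end{abstract}

\maketitle

\section{Introduction}
Foliations and contact structures on $3$-manifolds each come in a flexible and a rigid variety, and in both theories rigidity can be detected by a transverse flow. A foliation is taut precisely when some volume-preserving flow is transverse to it \cite{Sul}, and Novikov's theorem \cite{Nov} then forbids contractible closed orbits. A contact structure is always transverse to volume-preserving flows, for example its Reeb flows, and Hofer \cite{Hof} proved that it is tight as soon as one of its Reeb flows has no contractible closed orbit.

Eliashberg and Thurston proposed a single notion covering both situations (\cite{ETh}, Definition 3.5.3). We use it in the form in which it is applied in (\cite{Bow}, Remark 3.13): a confoliation is \emph{taut} if it is dominated by a closed $2$-form without contractible closed characteristics. Equivalently, it is transverse to a volume-preserving flow without contractible closed orbits. They conjectured that taut contact structures are tight (\cite{ETh}, Conjecture 3.5.14). Besides Hofer's case, this is known when the flow is also transverse to a taut foliation, by the filling argument of \cite{ETh}. Bowden \cite{Bow} proved that contact structures near a Reebless foliation are universally tight, and pointed out that these structures are taut, so that his theorem would follow from the conjecture. In this article we decide the conjecture. First of all, it fails, and it cannot be repaired by restricting the knot types of the closed orbits.

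\begin{thm}\label{flexible}
Let $\xi$ be a contact structure on a closed $3$-manifold $M$ and let $K\subset M$ be any knot. Then $\xi$ is transverse to a smooth volume-preserving flow with exactly two simple closed orbits, both isotopic to $K$. In particular, if $\pi_1(M)$ is infinite, then every contact structure on $M$, overtwisted or not, is taut.
\end{thm}

Such flows are nevertheless exceptional. Our main result is that the conjecture holds almost everywhere.

\begin{thm}\label{main}
Let $\xi=\ker\lambda$ be a contact structure on a closed $3$-manifold, and assume that its universal cover is not contactomorphic to the standard $\R^3$. For example, $\xi$ may be overtwisted. Let $\omega$ be any closed $2$-form dominating $\xi$. Then $\omega+s\,d\lambda$ has a contractible closed characteristic for almost every $s\geq0$. Moreover, the least period $T(s)$ of such a characteristic is a locally integrable function on $[0,\infty)$.
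\end{thm}

For $\omega=d\lambda$ this is Hofer's theorem. Call a confoliation \emph{stably taut} if it is dominated by a closed form that has no contractible closed characteristics and acquires none under $C^\infty$-small exact perturbations. Taut foliations have this property, so the next statement contains the theorem of Eliashberg and Thurston on their contact perturbations.

\begin{cor}\label{stable}
A stably taut contact structure is universally tight. More generally, a stably taut confoliation has a $C^0$-neighbourhood in which every contact structure has the standard $\R^3$ as its universal cover.
\end{cor}

This criterion needs neither a filling, nor a foliation, nor control of a Reeb flow. Here is one application.

\begin{cor}\label{pA}
Every contact structure transverse to a transitive pseudo-Anosov flow on a closed $3$-manifold is universally tight.
\end{cor}

On an atoroidal manifold all pseudo-Anosov flows are transitive \cite{Mos}. Earlier tightness results in this direction, due to Colin and Honda \cite{CH} and to Chaidez and Pan \cite{CP}, concern flows that are modelled by Reeb flows.

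The proof of Theorem \ref{main} runs as follows. We place the forms $\omega+s\,d\lambda$ along a very long neck in $(-\infty,0]\times M$. The holomorphic discs of Gromov, Eliashberg and Hofer have to cross this neck, and their area does not depend on its length. Slicing a disc gives contractible loops, and the area bound forces these to converge to closed characteristics for almost every $s$. The idea of varying a Hamiltonian structure slowly along a neck is due to Fish and Hofer \cite{FH}, who used it to prove almost existence theorems in the sense of \cite{HZ}. Since we only need the slices to converge, no compactness theory for punctured curves is required.

For Theorem \ref{flexible} we use the plugs of Wilson \cite{Wil}, in the volume-preserving and twisted forms introduced by G.~Kuperberg \cite{Kup}. The new observation is that they can be inserted along any Legendrian knot without losing transversality to the contact structure, and that the twisted plug then performs a contact surgery. Related constructions for Reeb flows are the surgery of Foulon and Hasselblatt \cite{FoH} and the semi-plugs of Kerman \cite{Ker}.

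In Section \ref{notions} we deduce the two corollaries and place stable tautness among the notions of tightness for confoliations compared in \cite{Bow}.

\subsection*{Conventions:} The manifold $M$ is closed, connected and oriented. Plane fields are smooth and cooriented, and contact structures are positive. Closed orbits may be multiply covered unless they are called simple.

\section{Confoliations, flows and holomorphic discs}
A plane field $\xi=\ker\lambda$ is a \emph{confoliation} if $\lambda\wedge d\lambda\geq0$. It is a foliation if equality holds everywhere and a contact structure if equality holds nowhere. A contact structure is \emph{overtwisted} if some embedded disc is tangent to it along its boundary, and \emph{tight} otherwise. It is \emph{universally tight} if its lift to the universal cover is tight. The standard structure on $\R^3$ is the kernel of $dz+x\,dy-y\,dx$.

A closed $2$-form $\omega$ \emph{dominates} $\xi$ if $\lambda\wedge\omega>0$. Its kernel is then spanned by a unique vector field $X$ with $\lambda(X)=1$, and $X$ preserves the volume form $\lambda\wedge\omega$. Conversely, if $X$ is positively transverse to $\xi$ and preserves a positive volume form $\mu$, then $\iota_X\mu$ dominates $\xi$. The closed orbits of $X$ are the \emph{closed characteristics} of $\omega$.

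If $\xi$ is contact, then
$$\omega_s=\omega+s\,d\lambda$$
dominates $\xi$ for all $s\geq0$. We write $X_s$ for the corresponding vector field, and $T(s)\in(0,\infty]$ for the infimum of the periods of its contractible closed orbits.

Volume-preserving flows can be built from closed curves by Sullivan's construction (\cite{Sul}, cf.\ \cite{Bow}, Section 2).

\begin{lem}\label{sullivan}
Let $\mathcal C\subset TM$ be an open set whose fibres are convex cones not containing $0$. If every point of $M$ lies on a closed curve with velocity in $\mathcal C$, then some smooth volume-preserving vector field takes its values in $\mathcal C$.
\end{lem}
\begin{proof}
We may take the curves to be smooth and embedded. In a thin tube $S^1\times D^2$ around one of them, all the circles $S^1\times\{x\}$ have velocity in $\mathcal C$. A bump form on $D^2$ gives a divergence-free field along these circles. Finitely many such fields have a sum that vanishes nowhere, and the sum lies in $\mathcal C$ by convexity.
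\end{proof}

The hypothesis of Theorem \ref{main} will be used in the following form.

\begin{lem}\label{cases}
If the universal cover of $(M,\xi)$ is not contactomorphic to the standard $\R^3$, then $(M,\xi)$ has a finite cover which is
\begin{itemize}
\item[(a)] overtwisted, or
\item[(b)] tight with $\pi_2\neq0$, or
\item[(c)] the tight $3$-sphere.
\end{itemize}
\end{lem}
\begin{proof}
By geometrisation and \cite{Hem}, the group $\pi_1(M)$ is residually finite. Hence an overtwisted disc in the universal cover embeds in a finite cover. If $\xi$ is universally tight and $\pi_2(M)=0$, then by geometrisation the universal cover is $S^3$ or $\R^3$. Each of these carries only one tight contact structure \cite{El2,El3}.
\end{proof}

\subsection{Filling by holomorphic discs}
In case (a) we let $F$ be an overtwisted disc whose characteristic foliation has a single singular point, which is elliptic, and has $\partial F$ as its only closed leaf. In case (b) we let $F$ be a homotopically non-trivial embedded sphere with exactly two singular points, both elliptic, and no closed leaves. Such surfaces exist, and after an isotopy we may assume that near each singular point there are coordinates in which
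$$\lambda=dz+x\,dy-y\,dx,\qquad F=\{z=0\}$$
(see \cite{Hof,Gei}). Set $W=(-\infty,0]\times M$, with first coordinate $a$, and regard $F$ as lying in $\partial W$. An almost complex structure $J$ on $W$ is \emph{standard} near a singular point if there $J\partial_a=\partial_z$ and $J|_\xi$ is lifted from the usual complex structure of the $(x,y)$-plane.

\begin{thm}[Gromov \cite{Gr}, Eliashberg \cite{El1}, Hofer \cite{Hof}]\label{bishop}
Let $J$ be an almost complex structure on $W$ that is tamed by an exact symplectic form and is standard near the singular points of $F$. Assume that $\partial W$ is strictly $J$-convex with complex tangencies $\xi$. Then for every $L>0$ there is a $J$-holomorphic disc that meets $\{a\leq-L\}$, whose boundary is an embedded curve in $F$, and which is homotopic relative to its boundary to a subdisc of $F$.
\end{thm}

This is what the usual proofs that fillable contact structures are tight, and that spheres can be filled, actually show (see also \cite{AH}). We recall why they only involve a compact part of $W$. A singular point emits an explicit Bishop family of discs. By the maximum principle, their boundaries are transverse to the characteristic foliation of $F$, and they wind once around the singular point. Suppose the family stays in $[-L,0]\times M$. Its area is bounded, exactness excludes sphere bubbles, and the winding number excludes disc bubbles. Together with automatic transversality, this allows the family to be continued. In case (a) it reaches the closed leaf, contradicting transversality. In case (b) it runs into the Bishop family of the other singular point and contracts $F$.

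\section{Long necks and closed characteristics}
Throughout this section $(M,\xi=\ker\lambda)$ is of type (a), (b) or (c), and $\omega$ dominates $\xi$. Let $R$ be the Reeb field of $\lambda$. Choose a complex structure $j$ on $\xi$ inducing its orientation, standard near the singular points of $F$ in cases (a) and (b). Define a norm on $\xi$ by $|w|^2=\omega(w,jw)$ and extend it to a Riemannian metric. Note that $\omega_s(w,jw)\geq|w|^2$ for all $s\geq0$.

Fix $s_1>0$ and a large constant $A$. Given $s_0\in(0,s_1)$ and an integer $n\geq1$, choose a smooth function $\sigma\colon(-\infty,0]\to(0,\infty)$ with $\sigma'>0$ such that
\begin{itemize}
\item $\sigma(a)=s_1+1+A(a+1)$ for $a\in[-1,0]$;
\item $\sigma$ maps an interval $I\subset(-\infty,-1)$ onto $[s_0,s_1]$ with slope $1/n$.
\end{itemize}
We call $I\times M$ the \emph{neck}. On $W$ we consider the closed form
$$\Omega=\omega+d(\sigma\lambda)=\omega_\sigma+\sigma'\,da\wedge\lambda .$$
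Let $\chi(a)\in[0,1]$ be a cut-off function that vanishes for $a\leq-1$ and equals $1$ near $0$. Define an almost complex structure by
$$J|_\xi=j,\qquad J\partial_a=Y:=(1-\chi)X_\sigma+\chi R .$$

\begin{lem}\label{tame}
If $A$ is large enough, independently of $s_0$ and $n$, then $\Omega$ tames $J$. Moreover, $J$ is tamed by an exact symplectic form, and $\partial W$ is strictly $J$-convex with complex tangencies $\xi$.
\end{lem}
\begin{proof}
Write a tangent vector as $v=p\,\partial_a+qY+w$ with $w\in\xi$. Then $Jv=-q\,\partial_a+pY+jw$. Since $\lambda(Y)=1$, we have
\begin{equation}\label{area}
(da\wedge\lambda)(v,Jv)=p^2+q^2 .
\end{equation}
Since $\iota_Y\omega_\sigma=\chi\,\iota_R\omega$, we also have
\begin{equation}\label{density}
\Omega(v,Jv)=\sigma'(p^2+q^2)+\omega_\sigma(w,jw)+\chi\,\omega(R,\,q\,jw-p\,w).
\end{equation}
The last term vanishes unless $\sigma'=A$. Its absolute value is at most $c\,(p^2+q^2)^{1/2}|w|$, where $c$ depends only on $\lambda$, $\omega$ and $j$. Thus $\Omega$ tames $J$ if $A>c^2/4$.

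In the same way, $e^{-Ca}d(e^{Ca}\lambda)$ takes the value
$$C(p^2+q^2)+d\lambda(w,jw)+d\lambda(Y,\,q\,jw-p\,w)$$
on $(v,Jv)$. As $Y$ is bounded, $d(e^{Ca}\lambda)$ tames $J$ for large $C$. Finally $-da\circ J=\lambda$, so the Levi form of $\partial W$ is $d\lambda(w,jw)>0$.
\end{proof}

\begin{prop}\label{cross}
For a suitable $A$ there is a constant $E$, independent of $s_0$ and $n$, with the following property. There is a $J$-holomorphic curve $u$ with $\int u^*\Omega\leq E$ that meets $\{a\}\times M$ for every $a\in I$. In cases (a) and (b) it is a disc in $W$ with boundary in $\partial W$. In case (c) it is a sphere in a larger symplectic manifold, to which $J$ extends as a tame almost complex structure.
\end{prop}
\begin{proof}
In cases (a) and (b), Theorem \ref{bishop} gives a disc that starts on $\partial W$ and reaches below the neck. It is homotopic to a subdisc of $F$, so its area is at most $E=\int_F|\omega_{\sigma(0)}|$.

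In case (c) write $\omega=d\nu$, so that $\Omega=d(\nu+\sigma\lambda)$. Take $A$ so large that $\lambda+t\nu$ is a contact form for $0\leq t\leq1/\sigma(0)$. By Gray's theorem, $\nu+\sigma(0)\lambda$ defines the tight contact structure on $\partial W$. Hence $\partial W$ is a convex boundary, and it is identified with the boundary of a star-shaped domain in $\C^2$. Regard this domain as lying in a suitably scaled $\C P^2$, and glue its complement to $W$. We obtain a connected, non-compact symplectic manifold $\widehat W$. Its second homology is generated by the line at infinity $\ell$, whose area $E$ does not depend on $s_0$ or $n$. Extend $J$ to a tame structure for which $\ell$ is holomorphic.

We now follow \cite{Gr}. The $J$-holomorphic spheres in the class $[\ell]$ are embedded by the adjunction formula, and their normal bundles have degree one. By automatic transversality \cite{HLS} their union is open. Suppose that they all lie in a compact set. Since $[\ell]$ has minimal positive area there is no bubbling, so their union is also compact. This is impossible, as $\widehat W$ is connected and non-compact. Hence one of these spheres reaches below the neck. It also meets $\ell$, because $[\ell]^2=1$, and so it crosses the neck.
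\end{proof}

\subsection{Slices of holomorphic curves}
Over the neck we write $u=(h,v)$, where $h$ takes values in $I$ and $v$ in $M$. Let $c$ be a regular value of $h$ in the interior of $I$, and put $s=\sigma(c)$. Then $h^{-1}(c)$ is a non-empty finite union of circles.

If $\tau\neq0$ is tangent to one of these circles, then $u_*\tau=qX_s+w$ with $w\in\xi$, and $dh(i\tau)=-q$. Since $c$ is regular, $q\neq0$. We can therefore parametrise each circle so that its image under $v$ is a loop $\gamma$ with
\begin{equation}\label{loop}
\dot\gamma=X_s(\gamma)+w,\qquad w\in\xi .
\end{equation}
All these loops are contractible in $M$. Indeed, in cases (a) and (b) each circle bounds a subdisc of the domain of $u$, and in case (c) there is nothing to prove. Summing over the loops, we set
$$G_n(s)=\sum_\gamma\int_\gamma\bigl(1+n|w|^2\bigr)\,dt .$$
By Sard's theorem $G_n$ is defined almost everywhere on $[s_0,s_1]$.

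\begin{lem}\label{energy}
We have $\int_{s_0}^{s_1}G_n(s)\,ds\leq E$.
\end{lem}
\begin{proof}
At a regular point of $h$, normalise $\tau$ so that $q=1$. By \eqref{area} and \eqref{density}, the form $u^*(da\wedge\lambda)$ is positive there, and
$$u^*\Omega\geq\Bigl(\frac1n+|w|^2\Bigr)u^*(da\wedge\lambda).$$
At all other points $u^*\Omega\geq0$. Fubini's theorem now gives
$$E\geq\int_I\;\sum_\gamma\int_\gamma\Bigl(\frac1n+|w|^2\Bigr)dt\,dc,$$
and $dc=n\,ds$.
\end{proof}

The contact condition prevents the loops from shrinking to points.

\begin{lem}\label{limit}
Fix $s\geq0$. Let $\gamma_n$ be contractible loops satisfying \eqref{loop}, with bounded periods $T_n$ and with $e_n=\int_{\gamma_n}|w|^2dt\to0$. Then $T(s)\leq\liminf T_n$.
\end{lem}
\begin{proof}
Pass to a subsequence along which $T_n$ converges to its lower limit $T_\infty$. The length of $\gamma_n$ is at most $CT_n+\sqrt{T_ne_n}$. If $T_\infty=0$, then $\gamma_n$ eventually lies in a coordinate ball, where it bounds a disc whose area is at most a constant times the square of its length. Stokes' theorem gives
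$$T_n=\int_{\gamma_n}\lambda\leq C'(T_n^2+T_ne_n).$$
This says that $1\leq C'(T_n+e_n)$, which is absurd. Hence $T_\infty>0$.

Reparametrised to have period one, the loops have derivatives bounded in $L^2$, so a subsequence converges uniformly. Since $e_n\to0$, the limit solves $\dot\gamma=T_\infty X_s(\gamma)$. It is a closed orbit of period $T_\infty$, and it is contractible because it is a uniform limit of contractible loops.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
\begin{proof}
A contractible closed orbit in a cover projects to a contractible closed orbit of the same period. By Lemma \ref{cases} we may therefore assume that we are in case (a), (b) or (c). Lemma \ref{limit} shows that $T$ is lower semicontinuous, and hence measurable.

Fix $0<s_0<s_1$. For almost every $s\in[s_0,s_1]$ all the numbers $G_n(s)$ are defined. For such an $s$ and each $n$, choose one of the loops in the corresponding slice. It has $T_n\leq G_n(s)$ and $e_n\leq G_n(s)/n$. If $\liminf G_n(s)$ is finite, then Lemma \ref{limit} applies to a subsequence realising this lower limit. Thus in all cases
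$$T(s)\leq\liminf_{n\to\infty}G_n(s).$$
By Fatou's lemma and Lemma \ref{energy} we obtain $\int_{s_0}^{s_1}T(s)\,ds\leq E$. The constant $E$ does not depend on $s_0$, so $T$ is integrable on $[0,s_1]$. In particular $T$ is finite almost everywhere.
\end{proof}

\section{Plugs along Legendrian knots}
We first put a contact structure and a dominating form into a common normal form. Let $S^1=\R/2\pi\Z$ and $Q=[-\delta,\delta]^2$. On $N=S^1\times Q$ we use coordinates $(\theta,r,z)$, and we set
$$\lambda_0=dz+dr+z\,d\theta,\qquad\text{so that}\qquad\lambda_0\wedge d\lambda_0=d\theta\wedge dr\wedge dz .$$

\begin{lem}\label{normal}
Let $\omega$ dominate a contact structure $\xi$ and let $L$ be a Legendrian knot. Then $\xi$ can be isotoped, through contact structures dominated by $\omega$, so that $L=\{r=z=0\}$ has a neighbourhood $N$ on which $\omega=d\theta\wedge dr$ and $\xi=\ker\lambda_0$. The isotopy fixes $L$ and has support in an arbitrarily small neighbourhood of $L$.
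\end{lem}
\begin{proof}
Let $w$ be a section of $\xi|_L$ that is nowhere tangent to $L$. Choose an annulus containing $L$ and tangent to $X+w$ along $L$. Near $L$ it is transverse to both $X$ and $\xi$.

Give the annulus coordinates $(\theta,r)$ with $L=\{r=0\}$ and $\lambda(\partial_r)>0$. After reversing $\theta$ if necessary, $\omega$ restricts to $g\,d\theta\wedge dr$ with $g>0$. Replacing $r$ by $\int_0^rg\,dr$ makes $g=1$. Now rescale $\lambda$ so that $\lambda(\partial_r)=1$ along $L$, renormalise $X$ accordingly, and let $z$ be the flow time of $X$ from the annulus. Then $\omega=d\theta\wedge dr$, and $\lambda=\lambda_0$ at all points of $L$.

Since $\lambda$ and $\lambda_0$ agree along $L$, their convex combinations are positive contact forms near $L$. Put $\rho=(r^2+z^2)^{1/2}$ and consider
$$\lambda+t\,\chi(\rho)(\lambda_0-\lambda),\qquad t\in[0,1],$$
where $\chi$ is a cut-off function equal to $1$ near $0$. As $\lambda_0-\lambda=O(\rho)$, the derivative of $\chi$ contributes a term $O(\rho\chi'(\rho))$ to the contact condition. We can choose $\chi$ with arbitrarily small support and with $\rho\chi'$ arbitrarily small. All these forms are then contact and positive on $\partial_z$. Gray's theorem gives the isotopy, which is stationary wherever the forms do not change.
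\end{proof}

Recall that a \emph{contact $(\pm1)$-surgery} on $L$ removes a standard convex neighbourhood of $L$ and glues in a tight solid torus, with coefficient $\pm1$ relative to the contact framing. The tight structure on the new solid torus is unique \cite{Hon}.

\begin{prop}\label{plug}
Let $\omega$ dominate a contact structure $\xi$ on $M$ and let $L$ be a Legendrian knot. Let $(M',\xi')$ be either $(M,\xi)$ or the result of a contact $(\pm1)$-surgery on $L$. Then $\xi'$ is dominated by a closed form $\omega'$ whose simple closed characteristics are the following:
\begin{itemize}
\item one for each simple closed characteristic of $\omega$ disjoint from $L$;
\item two further circles, which are isotopic to $L$ if no surgery is performed.
\end{itemize}
\end{prop}
\begin{proof}
It suffices to dominate a contact structure isotopic to $\xi'$, so we work in the neighbourhood $N$ of Lemma \ref{normal}, with $\delta<1$.

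\emph{The plug.} Let $B_\pm\subset Q$ be the discs of radius $\delta/4$ about the points $c_\pm=(0,\pm\delta/2)$. Define $H(r,z)=r\,k(r,z)$, where $k=1$ outside $B_\pm$. On $B_\pm$ we take $k$ to be a fixed non-decreasing function of the distance $\rho$ to $c_\pm$, equal to $\rho^2$ near $c_\pm$ and to $1$ near $\partial B_\pm$. Then $H$ is even in $z$ and vanishes exactly on $\{r=0\}$. On $B_\pm$ we have $H_r=k+r^2k'(\rho)/\rho$. Thus $H_r>0$ everywhere except at $c_\pm$, where $dH=0$.

For a function $f$ with support in the interior of $Q$, the form
$$\omega'=d\theta\wedge dH+f\,dr\wedge dz$$
is closed and agrees with $\omega$ near $\partial N$. It is the contraction of $d\theta\wedge dr\wedge dz$ with
$$V=f\,\partial_\theta+V_0,\qquad V_0=H_r\,\partial_z-H_z\,\partial_r .$$
Hence it dominates $\ker\lambda_0$ if and only if
\begin{equation}\label{trans}
\lambda_0(V)=H_r-H_z+zf>0 .
\end{equation}
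Let $b$ be a function that is odd in $z$, has compact support in the interior of $Q\setminus\{z=0\}$, satisfies $zb\geq0$, and equals $1$ on $B_+$. Take $f=Cb$. Outside $B_\pm$ we have $H_r-H_z=1$, so \eqref{trans} holds on all of $Q$ for large $C$.

The circles $S^1\times\{c_\pm\}$ are closed orbits of $V$, and $z$ increases strictly along all other orbits in $N$. An orbit that enters at $(\theta,0,-\delta)$ converges to $S^1\times\{c_-\}$ and never leaves. An orbit that enters at $(\theta,h,-\delta)$ with $h\neq0$ follows the curve $\{H=h\}$. It leaves at $(\theta+\Delta(h),h,\delta)$, where
$$\Delta(h)=\int_{\{H=h\}}\frac{f}{H_r}\,dz .$$
This integral vanishes, since $f$ is odd and $H$ is even. So the orbits of $\omega$ that meet $L$ are trapped, and all others pass through $N$ with the same entry and exit points as before. This proves the proposition when there is no surgery.

\emph{The surgery.} Let $\phi(r)$ equal $0$ near $r=-\delta$ and $\pm2\pi$ near $r=\delta$. Cut $N$ along the annulus $\{z=0\}$, and glue the lower half to the upper half by the germ along this annulus of
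$$\Phi(\theta,r,z)=(\theta+\phi(r),r,z).$$
The annulus induces the contact framing of $L$, so the two signs of $\phi$ give the two surgeries with coefficient $\pm1$. The map $\Phi$ preserves $d\theta\wedge dr$, and $\Phi^*\lambda_0=\lambda_0+z\phi'(r)\,dr$.

We keep $\lambda_0$ on the upper half. On the lower half we use
$$\lambda'=\lambda_0+\kappa(z)\,z\,\phi'(r)\,dr,$$
where $\kappa=0$ for $z\leq-\eta$, $\kappa=1$ for $z\geq-\eta/2$, and $|\kappa'|\leq4/\eta$. One computes
$$\lambda'\wedge d\lambda'=\bigl(1-z^2\kappa'(z)\phi'(r)\bigr)\,d\theta\wedge dr\wedge dz ,$$
which is positive for small $\eta$. We obtain a contact form on the surgered manifold.

Let us check that this is a contact surgery. The field $r\partial_r+z\partial_z$ preserves $\ker\lambda_0$, so rounding the corners of $N$ gives a standard convex neighbourhood of $L$. If we use $\Phi$ to extend the coordinates of the lower half over the upper half, then the new contact form is given by the formula for $\lambda'$ on the whole new solid torus. The same formula defines a contact form on $\R^3$. Its kernel is a connection over the $(\theta,r)$-plane, which is complete because the coefficients grow at most linearly in $z$. A contact structure that is a complete connection is tight (\cite{ETh}, cf.\ the proof of Lemma 3.2 in \cite{Bow}). Hence the new solid torus is tight.

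\emph{The twisted plug.} The gluing adds $\phi(h)$ to the rotation $\Delta(h)$, and it remains to cancel this. Let $Q^+=Q\cap\{z\geq0\}$ and let $\psi$ be the polar angle about $c_+$. There is a smooth map
$$\Psi\colon Q^+\setminus\{c_+\}\to S^1$$
that equals $\phi(r)$ near $\{z=0\}$, equals $0$ near the other three sides, and equals one of $\pm\psi$ near $c_+$. Indeed, the prescribed boundary values have degree $\pm1$.

Put $f_1=V_0(\Psi)$. This function vanishes near $\partial Q^+$. Near $c_+$ we have $H=r(r^2+\zeta^2)$ with $\zeta=z-\delta/2$, and therefore
$$V_0(\psi)=\frac{r(3r^2+\zeta^2)+2r\zeta^2}{r^2+\zeta^2}=3r .$$
So $f_1$ is smooth at $c_+$, and we extend it by zero to $Q$.

Now choose $b$ as above, but equal to $1$ also on the support of $f_1$, and take $f=f_1+Cb$. Again \eqref{trans} holds for large $C$. Choose $\eta$ so small that $f=0$ and $H=r$ for $|z|\leq\eta$. On this region $V=\partial_z$ and $\lambda'(V)=1$. Thus $\omega'$ descends to the surgered manifold and dominates the new contact structure.

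For $h\neq0$, the contribution of $f_1$ to $\Delta(h)$ is the total change of $\Psi$ along $\{H=h\}\cap Q^+$, which is $-\phi(h)$ modulo $2\pi$. The contribution of $Cb$ is zero. Entry and exit points therefore match, and we conclude as before.
\end{proof}

\subsection{Proof of Theorem \ref{flexible}}
\begin{proof}
By a theorem of Ding and Geiges \cite{DG}, $(M,\xi)$ is obtained from the tight $3$-sphere by contact $(\pm1)$-surgeries on the components of a Legendrian link. The Reeb flow of an irrational ellipsoid has two simple closed orbits. Starting from this flow, apply Proposition \ref{plug} to each component in turn. We obtain a closed form that dominates $\xi$ and has only finitely many simple closed characteristics.

Choose a point on each of them. Contact isotopies act transitively on finite configurations of points of a given size \cite{Boo}, so some Legendrian knot $L$ isotopic to $K$ passes through all the chosen points. Apply Proposition \ref{plug} to $L$, without surgery. The resulting form has exactly two simple closed characteristics, both isotopic to $K$.

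Finally, an infinite $3$-manifold group contains an element of infinite order. If $K$ represents such an element, then no closed orbit, simple or not, is contractible.
\end{proof}

\section{Notions of tautness for confoliations}\label{notions}
In view of Theorem \ref{flexible}, tautness has to be strengthened if it is to imply any rigidity.

\begin{defn}[Stable tautness]
A confoliation is \textbf{stably taut} if it is dominated by a closed form $\omega$ such that $\omega+d\beta$ has no contractible closed characteristic for any $1$-form $\beta$ in some $C^\infty$-neighbourhood of zero.
\end{defn}

\begin{proof}[Proof of Corollary \ref{stable}]
The plane fields dominated by $\omega$ form a $C^0$-open set. If $\ker\lambda$ is a contact structure in this set, then $\omega+s\,d\lambda$ has no contractible closed characteristic for small $s$. By Theorem \ref{main} its universal cover is the standard $\R^3$.
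\end{proof}

For a contact structure as in Theorem \ref{main} we can say more about the flows of Theorem \ref{flexible}. They are rare in the sense of topology, and they come very close to having a contractible closed orbit.

\begin{cor}\label{generic}
Let $\xi$ be as in Theorem \ref{main}.
\begin{enumerate}
\item Among the closed forms dominating $\xi$, those with a contractible closed characteristic contain a $C^\infty$-open and dense set.
\item If $X$ is volume-preserving and transverse to $\xi$, then there are contractible loops $\gamma_k$ for which both $\sup|\dot\gamma_k-X|$ and $\int_{\gamma_k}|\dot\gamma_k-X|\,dt$ tend to zero.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Density follows from Theorem \ref{main}. Suppose that a simple closed characteristic has a contractible iterate. In a flow box along it we have $\omega=dx\wedge dy$, with flow coordinate $t$. Adding $d(g\,dt)$, for a suitable small function $g$ that vanishes to second order along the orbit, makes the orbit non-degenerate. It then persists under all small perturbations, and its iterate stays contractible.

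(2) Normalise $\lambda$ so that $X=X_0$. The function $T$ is integrable near $0$ and $1/s$ is not, so there are $s_k\to0$ with $s_kT(s_k)\to0$. Since $|X_s-X_0|\leq Cs$, the shortest contractible closed orbits of $X_{s_k}$ are as required.
\end{proof}

\begin{rem}
Part (2) is the form of the conjecture that is needed in (\cite{Bow}, Remark 3.13). The flows described there are transverse to a taut foliation outside some incompressible thickened tori. On each torus slice they follow the kernel of a closed non-singular $1$-form. A loop as in (2) either stays near a single slice, where some closed $1$-form is positive on it, or is transverse to the taut foliation. In neither case can it be contractible. This completes the route to Theorem 1.1 of \cite{Bow} that is suggested there.
\end{rem}

\subsection{Pseudo-Anosov flows}
Let $X$ be a continuous non-singular vector field. An \emph{$\epsilon$-loop} is a closed $C^1$-curve with $|\dot\gamma-X(\gamma)|<\epsilon$.

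\begin{prop}\label{chains}
Suppose that for every $\epsilon>0$ each point of $M$ lies on an $\epsilon$-loop, and that for some $\epsilon>0$ no $\epsilon$-loop is contractible. Then every contact structure transverse to $X$ is stably taut, and hence universally tight.
\end{prop}
\begin{proof}
Let $\mathcal C$ consist of the positive multiples of vectors $v$ with $|v-X|<\epsilon$. For small $\epsilon$ this open cone field is transverse to the contact structure. A closed curve with velocity in $\mathcal C$ can be reparametrised as an $\epsilon$-loop, so it is not contractible. Lemma \ref{sullivan} gives a dominating closed form whose kernel is spanned by a vector field in $\mathcal C$, and the kernels of all nearby forms have the same property.
\end{proof}

We take a pseudo-Anosov flow $\varphi_t$ to be generated by a Lipschitz vector field, as the usual models are, and we use the following standard properties (see \cite{Mos,FM}). The manifold is covered by finitely many flow boxes. The transversal of each box is a disc about the vertex of a Euclidean cone of angle $p\pi$ with $p\geq2$, and the stable and unstable foliations induce its vertical and horizontal foliations. The stable plaques of a box form a metric tree. We write $d^u(x,y)$ for the distance between the stable plaques of $x$ and $y$, and we define $d^s$ in the same way using unstable plaques. Then:
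\begin{itemize}
\item For some $\tau>0$, the map $\varphi_\tau$ multiplies $d^u$ by at least $6$ and divides $d^s$ by at least $6$. This holds for all sufficiently close pairs of points, whichever boxes are used.
\item In the universal cover $\widetilde M$, each non-singular stable leaf is a properly embedded separating plane that meets each box in at most one plaque.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{pA}]
By transitivity every point lies on an $\epsilon$-loop. In view of Proposition \ref{chains}, it suffices to rule out contractible $\epsilon$-loops for small $\epsilon$. Such a loop lifts to a closed curve in $\widetilde M$. Sampling it at the times $n\tau$ gives a bounded sequence $(x_n)_{n\geq0}$ in which $x_{n+1}$ is $O(\epsilon)$-close to $\varphi_\tau(x_n)$.

Fix a small $\delta>0$, and then take $\epsilon$ much smaller. We construct points $y_n$, each lying on a non-singular stable leaf $L_n$ and on the same transversal of some box as $x_n$, such that
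\begin{equation}\label{pair}
\delta\leq d^u(x_n,y_n)\leq4\delta,\qquad d^s(x_n,y_n)\leq2\delta .
\end{equation}
Choose any such $y_0$. Given $y_n$, put $x'=\varphi_\tau(x_n)$ and $y'=\varphi_\tau(y_n)$. Choose a box that contains a ball of a fixed radius about $x'$, and slide $x'$ and $y'$ along the flow to the transversal through $x_{n+1}$. In this box
$$d^u(x',y')\geq6\delta,\qquad d^s(x',y')\leq\delta/3,$$
while $d^u(x',x_{n+1})$ and $d^s(x',x_{n+1})$ are less than $\delta$.

The Euclidean geodesic from $x'$ to $y'$ projects monotonically to a geodesic in each of the two trees of plaques. Choose $y_{n+1}$ on it, on a non-singular stable leaf, with $2\delta\leq d^u(x',y_{n+1})\leq3\delta$. Then \eqref{pair} holds for $n+1$. Also choose $z_n$ on this geodesic with $d^u(x',z_n)=9\delta/2$.

Let $U_n$ be the component of $\widetilde M\setminus L_n$ containing $x_n$. It is invariant under the flow, so it contains $x'$. The leaf $L_{n+1}$ separates $x'$ from $y'\in L_n$, but it does not separate $x'$ from $x_{n+1}$. Hence $\overline U_{n+1}\subset U_n$, and the sets $U_n\setminus\overline U_{n+1}$ are pairwise disjoint.

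The point $z_n$ lies in $U_n\setminus\overline U_{n+1}$, and its $d^u$-distance from both $L_n$ and $L_{n+1}$ exceeds $\delta$. So this set contains a ball about $z_n$ whose radius does not depend on $n$. We have found infinitely many disjoint balls of the same radius in a bounded subset of $\widetilde M$, which is a contradiction.
\end{proof}

\subsection{Comparison with tightness}
Following \cite{Bow}, a confoliation is \emph{$p$-tight} if all contact structures in some $C^0$-neighbourhood of it are tight. This implies $s$-tightness in the sense of Vogel \cite{Vog} and tightness in the sense of \cite{ETh} (see \cite{Bow}, Section 4). Together with Novikov's theorem and Corollary \ref{stable}, this gives the inclusions
$$\{\text{taut foliations}\}\subset\{\text{stably taut}\}\subset\{p\text{-tight}\}\subset\{s\text{-tight}\}\subset\{\text{tight}\}.$$
By Theorem \ref{flexible}, the taut confoliations are not contained even in the largest of these classes.

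Corollary \ref{stable} shows that stably taut contact structures exist only on aspherical manifolds. We do not know whether this and universal tightness are the only restrictions.

\begin{qu}
Is every universally tight contact structure on a closed aspherical $3$-manifold stably taut?
\end{qu}

\end{document}
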